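# Three-dimensional localization of matter waves up to the recoil energy by identical atoms in a randomly filled lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Atoms pinned at random sites of a cubic optical lattice form a static disordered medium for a matter wave of another species. The evidence for positive-energy localized states in this medium has so far been numerical. We prove exponential and dynamical localization for the exact model, in which the scatterers are identical and only the site occupations are random. When the scattering length is half the lattice spacing and the filling is close to one, localization holds from zero to the recoil energy, apart from finitely many intervals of arbitrarily small total length. At high filling it also occurs at unitarity and for large negative scattering lengths. For any filling, it holds on an interval starting at zero energy if the scattering length is positive and less than 0.572 lattice spacings. In each case an open sample of side $L$ holds of order $L^3$ states that stay trapped for times exponential in $L$.

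## I. Introduction

Ultracold atoms allow Anderson localization to be studied in media that are known microscopically. In the scheme of Gavish and Castin [1], atoms occupy the sites of a deep lattice of spacing $d$ with probability $p$, and each scatters the matter wave with the same effective scattering length $a$. Massignan and Castin [2] studied its three-dimensional version numerically, with a few thousand scatterers. They found many long-lived localized states at low positive energy when $1/a\approx 2p^{1/3}/d$. Antezza, Castin and Hutchinson [3] reached about $5\times10^5$ scatterers and found evidence of mobility edges. They obtained no evidence of localization at unitarity or for $a<0$, and they left the nearly full lattice aside.

The mathematical results known to us do not cover this model. For point scatterers on a lattice, localization has been proved at negative energy and for continuously distributed couplings [4,5]. For two-valued disorder, it has been proved near the bottom of the spectrum for bounded potentials in the continuum [6] and for nearest-neighbor hopping [7], recently in every dimension [8]. Those proofs rest on unique continuation estimates for a local equation. Here the disorder sees the wave only at the lattice sites, and these sites are coupled at all distances. The corresponding result for long-range hopping [9] is one-dimensional and assumes a rational dispersion relation.

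In this paper we prove localization at positive energy in the model of [1,2] itself. The main result is not confined to a spectral edge. As $p\to1$ it covers almost all of the positive-energy band gap of the full lattice. For $a=d/2$, the value recommended by [2] in this limit, the gap extends from zero to the recoil energy. Above that energy, waves with nodes on the lattice planes are never scattered, and Hislop, Kirsch and Krishna showed that they produce unbounded transport [10].

The induction on length scales is that of Fröhlich and Spencer, in the form of von Dreifus and Klein [11]. Detuning a resonance by changing single sites is an idea found in [6,12], and revealing the disorder in a chosen order is used in [8,12]. We also borrow the random isolation trick of Valiant and Vazirani [13]. Exceptional energy intervals like ours occur in [14]. Two ingredients replace unique continuation: a proof that eigenvectors take many widely separated magnitudes, and a rank bound on how often a resonance can be detuned.

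Section II reduces the model to a lattice problem. Section III states the results and derives the two infinite-volume ones from a finite-volume criterion. Section IV proves the criterion and treats finite samples. We conclude in Sec. V.

## II. The model

### A. The disordered Hamiltonian

We set $d=1$ and $\hbar^2/2m=1$, so that the recoil energy is $\pi^2$. We assume $a\neq0$ and allow $a=\infty$. The occupations $\omega_j\in\{0,1\}$, $j\in\mathbb Z^3$, are independent with mean $p\in(0,1)$, and $\bar p=\min(p,1-p)$.

For sites, $|j|$ is the maximum norm and $\Lambda_L(x)=\{j:|j-x|\le L\}$. The Euclidean norm is $|\cdot|_2$, and $\chi_j$ is the indicator of the unit cube centered at $j$. The positive constants $C,c$ may change from line to line.

The wavefunctions are

$$\psi(\mathbf r)=\varphi(\mathbf r)+\sum_j q_j\frac{e^{-|\mathbf r-j|_2}}{|\mathbf r-j|_2},\qquad \varphi\in H^2(\mathbb R^3),\quad q\in\ell^2 .$$

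Near a site, $\psi=q_j/|\mathbf r-j|_2+b_j+o(1)$, and we impose the contact conditions

$$b_j+q_j/a=0\ \text{ if }\omega_j=1,\qquad q_j=0\ \text{ if }\omega_j=0. \tag{1}$$

On this domain $H\psi=-\Delta\psi-4\pi\sum_jq_j\delta(\mathbf r-j)$ is self-adjoint [15, Sec. III.1]. It is the Hamiltonian of [2].

Since $(1-\Delta)\varphi=(H+1)\psi$, the operator $\chi_j(H+i)^{-1}$ is compact and, uniformly in $\omega$,

$$\|q\|+\|b\|\le C(\|\psi\|+\|H\psi\|). \tag{2}$$

Almost surely there are arbitrarily large empty cubes, so the spectrum contains $[0,\infty)$. The energies considered below therefore do not lie in a spectral gap of the disordered system.

### B. The band gap of the full lattice

For $\theta\in[-\pi,\pi]^3$ and $n\in\mathbb Z^3$, put $k_n=\theta+2\pi n$ and $e_n=1/(k_n^2-E)$. Define

$$S_E(\theta)=-1+\sum_{j\ne0}\frac{e^{-i\theta\cdot j-|j|_2}}{|j|_2}+4\pi\sum_n\Big(e_n-\frac1{k_n^2+1}\Big). \tag{3}$$

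This function increases with $E$. For $0\le E<\pi^2$ its only pole is on the sphere $\theta^2=E$. Away from the pole it increases with each $\cos\theta_i$ (Appendix A). Hence

$$S_E\le s_0(E):=S_E(0)\ \text{ inside the sphere},\qquad S_E\ge s_1(E):=S_E(\pi,\pi,\pi)\ \text{ outside it}.$$

We put $s_0(0)=-\infty$. The positive-energy gap of the full lattice is

$$\mathcal G_a=\{0<E<\pi^2:\ s_0(E)<-1/a<s_1(E)\}. \tag{4}$$

We use three tabulated lattice sums [16]:

- $s_1(0)=-\mathcal M$, where $\mathcal M=1.74756\ldots$ is the Madelung constant;
- $\lim_{E\to0}[s_0(E)+4\pi/E]=-2.83729\ldots$;
- $\sum_{n\neq0}|n|_2^{-4}=16.5323\ldots$

From Eq. (3), keeping only the first two shells of positive terms in $s_1$,

$$s_0(\pi^2)\le-\frac4\pi-2.837+\frac{16.533}{3\pi}<-2.35,\qquad s_1(\pi^2)\ge-\mathcal M+\frac4\pi\Big(\frac86+\frac{24}{110}\Big)>0.22 .$$

Thus $\mathcal G_a$ is a nonempty interval whenever $1/a>-0.22$. It is all of $(0,\pi^2)$ when $1.75\le1/a\le2.35$.

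### C. An equivalent lattice problem

Let $I_0\subset[0,\pi^2)$ be a compact interval. Call a real number $\zeta$ *admissible* if $s_0<-\zeta<s_1$ throughout $I_0$. Such a number exists when $I_0$ is short enough, and we take $\zeta\ne1/a$.

Write $S_E+\zeta=4\pi e_0+\sigma(\theta)$, where $\sigma$ is regular on the Brillouin zone. Then

$$\hat B(\theta):=\frac1{S_E(\theta)+\zeta}=\frac{\theta^2-E}{4\pi+(\theta^2-E)\sigma(\theta)} \tag{5}$$

is periodic and analytic, because the last denominator never vanishes. The convolution operator $B$ with this symbol is real and symmetric. Uniformly on $I_0$, for some $0<\bar\mu\le1$,

$$\sum_j|B(j)|e^{\bar\mu|j|}\le C,\qquad -C\le\partial_E\hat B=-4\pi\hat B^2\sum_ne_n^2\le-c . \tag{6}$$

Define

$$h(E)=B+v\,\omega,\qquad v=(1/a-\zeta)^{-1}. \tag{7}$$

For $\psi$ in the domain of $H$, put $f=(H-E)\psi$ and $u=b+\zeta q$. Fourier transformation and Poisson summation give

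$$\hat\psi(k)=\frac{\hat f(k)+4\pi\hat q(k)}{k^2-E},\qquad \hat b=S_E\,\hat q+\sum_ne_n\hat f(k_n).$$

Hence $\hat q=\hat B\hat u-\hat B\sum_ne_n\hat f(k_n)$. The conditions (1) read $q=-v\omega u$, so that

$$h(E)u=\mathcal Jf,\qquad \psi=\sum_ju_j\,\mathcal K(\cdot-j)+\mathcal Rf,\qquad \hat{\mathcal K}(k)=\frac{4\pi\hat B(k)}{k^2-E}. \tag{8}$$

At fixed $\theta$, the operator $\mathcal J$ is the row $(\hat Be_n)$, and $\mathcal R$ is the matrix $(\delta_{nn'}e_n-4\pi\hat Be_ne_{n'})$. Both are bounded: $\hat Be_0$ is bounded by Eq. (5), and $\mathcal R_{00}=\sigma\hat Be_0$.

The function $\hat{\mathcal K}$ is analytic in a strip, where it is $O((1+|k|^2)^{-1})$. So $\|\chi_j\mathcal K\|\le Ce^{-\bar\mu|j|}$, after decreasing $\bar\mu$ if necessary.

Conversely, if $0\neq u\in\ell^2$ and $h(E)u=0$, then $\sum_ju_j\mathcal K(\cdot-j)$ has $q=Bu$ and $b+\zeta q=u$. It is an eigenfunction of $H$ with energy $E$.

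## III. Localized states

### A. What is proved?

We say that $H$ is *localized in a compact set $I$, with length at most $\xi$*, if the following two properties hold.

(a) Almost surely the spectrum in $I$ is pure point, and every eigenfunction with energy in $I$ satisfies $\|\chi_j\psi\|\le C_\psi e^{-|j|/\xi}$.

(b) For some $C,\gamma>0$ and all sites $x,y$,

$$\mathbb E\,\sup_F\|\chi_xF(H)\chi_y\|\le Ce^{-|x-y|^\gamma},$$

where $F$ runs over the Borel functions supported in $I$ with $|F|\le1$.

Property (b) includes the time evolution. It bounds all position moments of a compactly supported initial state, projected on $I$, uniformly in time.

Let $Z_a$ be the set of energies in $\mathcal G_a$ that are eigenvalues of a lattice with at most 3010 vacancies. The number 3010 has no physical significance.

**Result 1 (nearly full lattice).** *Let $1/a>-0.22$. The set $Z_a$ is countable and closed in $\mathcal G_a$. For every compact $I\subset\mathcal G_a\setminus Z_a$ there are $p_0<1$ and $\xi<\infty$, depending only on $a$ and $I$, such that $H$ is localized in $I$ with length at most $\xi$ for all $p_0<p<1$.*

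One may thus take for $I$ the whole gap minus finitely many intervals of arbitrarily small total length.

**Result 2 (any filling).** *Let $0<a<1/\mathcal M=0.572\ldots$ and $0<p<1$. Then $H$ is localized in $[0,E_*]$ for some $E_*>0$. For fixed $p$ and $0<\epsilon<1$, one may take $E_*=(1-\epsilon)4\pi pa$ when $a$ is small enough.*

The energy $4\pi pa$ is the mean-field shift.

**Result 3 (open sample).** *Suppose that $H$ is localized in an interval $I\subset[0,\infty)$ of positive length. Let $H_L$ contain only the scatterers in $\Lambda_L(0)$. There is $c>0$ such that, almost surely for all large $L$, there is a subspace of dimension at least $cL^3$, spanned by cut-off eigenfunctions of $H$ with energies in $I$, whose unit vectors satisfy, for all times $\tau$,*

$$\big\|\mathbf 1_{|\mathbf r|>L+1}\,e^{-iH_L\tau}\Psi\big\|\le(1+|\tau|)\,e^{-cL}.$$

### B. A finite-volume criterion

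Let $\mathbb T_L(x)$ be the cube $\Lambda_L(x)$ with periodic boundary conditions. On this torus, $h$ acts on periodic functions, with $\omega$ continued periodically.

**Criterion.** *Let $\zeta$ be admissible on $I_0$. There are constants $\ell_*$ and $C$, depending only on $I_0$ and $\zeta$, with the following property. Suppose that*

$$\ell_0\ge\ell_*,\qquad \bar p\ge\ell_0^{-6},\qquad \ell_0^{-1}\le|v|\le\ell_0,\qquad \ell_0^{-1/4}\le\delta\le1,$$

*and that, for a compact interval $I\subset I_0$,*

$$\mathbb P\big(\text{for some }E\in I,\ h(E)\text{ on }\mathbb T_{\ell_0}\text{ has an eigenvalue in }(-\delta,\delta)\big)\le\ell_0^{-6020}. \tag{9}$$

*Then $H$ is localized in $I$ with length at most $C/\delta$.*

### C. Application to the nearly full lattice

We prove Result 1. The set $Z_a$ is countable, since there are countably many configurations with finitely many vacancies and each has countably many eigenvalues.

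It suffices to work on short intervals $I_0\subset\mathcal G_a$ with a fixed admissible $\zeta$. For the full lattice, $B+v$ has the nonvanishing analytic symbol $v(S_E+1/a)/(S_E+\zeta)$. Its inverse $\Gamma$ has an exponentially decaying kernel, continuous in $E$.

If $V$ is the set of vacancies, then $h=\Gamma^{-1}-v\mathbf 1_V$. Put $A_V=(1-v\Gamma)|_V$. The operator $h$ is invertible exactly when $A_V$ is, and then

$$\|h^{-1}\|\le C(1+\|A_V^{-1}\|).$$

By Sec. II C, $Z_a$ consists of the zeros of $\det A_V(E)$ with $|V|\le3010$.

Consider a sequence with $|V_i|\le3010$, $E_i\to E$ and $\det A_{V_i}(E_i)\to0$, either on $\mathbb Z^3$ or on tori of diverging size. Along a subsequence, each separation between two vacancies is constant or tends to infinity. The matrices then converge to a direct sum of matrices $A_{V'}(E)$ on $\mathbb Z^3$. One block is singular, so $E\in Z_a$.

This shows that $Z_a$ is closed. It also shows that, for a compact interval $I\subset I_0\setminus Z_a$, there is $\delta>0$ such that $\|h^{-1}\|\le1/\delta$ on every large torus with at most 3010 vacancies.

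Take $\ell_0=\lceil(1-p)^{-1/6}\rceil$. For $p$ close to one, the probability of more than 3010 vacancies is at most

$$\big[(2\ell_0+1)^3(1-p)\big]^{3011}\le\ell_0^{-6020}.$$

The criterion applies with a $\delta$ that does not depend on $p$.

### D. Application to an arbitrary filling

Result 2 follows from a Lifshitz-tail argument, as for weak lattice disorder [17]. Choose $\mathcal M<\zeta<1/a$. This $\zeta$ is admissible near $E=0$, and $v>0$.

At $E=0$ we have $\hat B_0\ge c\theta^2$. Equations (5) and (6) give $\partial_E\hat B=-1/4\pi+O(\theta^2+E)$. So for fixed $0<\eta<1/4$ and small $E\ge0$,

$$h(E)\ge c(-\Delta_{\rm lat})+v\omega-(1+\eta)E/4\pi,$$

where $\Delta_{\rm lat}$ is the nearest-neighbor Laplacian.

Divide $\mathbb T_{\ell_0}$ into boxes with sides between $s=\lceil\ln\ell_0\rceil$ and $2s$, and drop the bonds between boxes. Except with probability $C\ell_0^3e^{-cs^3}\le\ell_0^{-6020}$, every box has an occupied fraction of at least $(1-\eta)p$.

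On a box, write a function as $w=w_0+w_1$, with $w_0$ constant and $w_1$ of zero mean. The kinetic term is at least $cs^{-2}\|w_1\|^2$, and

$$\|\omega w\|^2\ge(1-\eta)^2p\|w_0\|^2-\eta^{-1}\|w_1\|^2 .$$

With $v'=\min(v,c'\eta s^{-2})$ and $c'$ small, it follows that

$$h(E)\ge(1-\eta)^2pv'-(1+\eta)E/4\pi\ge\eta pv'\qquad\text{for }0\le E\le4\pi(1-4\eta)pv'.$$

The criterion applies with $\delta=\eta pv'$ once $\ell_0$ is large.

For $a\to0$, take $\zeta=2$ and $\ell_0=\lceil a^{-5}\rceil$. Then $v'=v\ge a$ and $\delta\ge\ell_0^{-1/4}$ for small $a$. This gives the second assertion, with $\epsilon=4\eta$.

## IV. From a finite box to the infinite medium

In the proof of the criterion, constants depend only on $I_0$ and $\zeta$, and $\ell_*$ is taken sufficiently large.

### A. Regular sites

At scale $\ell$, put $K=e^{\sqrt\ell}$ and $\varepsilon=K^{-10}$. A site $x$ is *regular* at energy $E$, with rate $\mu$, if there is a real $g$ supported in $\Lambda_\ell(x)$ such that

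$$hg=\delta_x+r,\qquad\sum_y|g(y)|e^{\mu|y-x|}\le K,\qquad\sum_y|r(y)|e^{\mu|y-x|}\le\varepsilon. \tag{10}$$

This depends only on the occupations in $\Lambda_\ell(x)$. At a regular site, every bounded $u$ satisfies

$$u(x)=\langle g,hu\rangle-\langle r,u\rangle . \tag{11}$$

On a larger torus the same identity holds, with $g$ and $r$ periodized.

We call $x$ *good* if it is regular for both values of $\omega_x$, and *bad* otherwise.

Appendix C shows that $x$ is regular at scale $L$, with rate $\mu-11/\sqrt L$, whenever $11/\sqrt L<\mu\le\bar\mu$ and the Green's function on $\mathbb T_L(x)$ obeys

$$|h^{-1}(y,x)|\le e^{\sqrt L/2}e^{-\mu|y-x|}. \tag{12}$$

Set $L_0=\ell_0$ and $L_{k+1}=L_k^{1000}$. If $\|h^{-1}\|\le1/\delta$, the Combes–Thomas argument and Eq. (6) give $|h^{-1}(y,x)|\le(2/\delta)e^{-c\delta|y-x|}$. We therefore choose the rates

$$\mu_k=c\delta-11\sum_{i\le k}L_i^{-1/2}\ \ge\ c\delta/2\ \ge\ 1/\ell_0 .$$

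For two sites at distance greater than $2L_k$, let $P_k$ be the probability that both are irregular at scale $L_k$, with rate $\mu_k$, at a common energy in $I$. By Eq. (9), $P_0\le L_0^{-6020}$. We shall prove

$$P_k\le L_k^{-6020}\ \Longrightarrow\ P_{k+1}\le\exp(-L_{k+1}^{1/100}), \tag{13}$$

which then iterates.

For this step, write

$$\ell=L_k,\quad \mu=\mu_k,\quad L=\ell^{1000},\quad N=2L+1,\quad t=L^{1/4},\quad J=\lceil L^{1/100}\rceil .$$

The letters $K$ and $\varepsilon$ refer to scale $\ell$. Let $\mathcal C$ be the set of bad sites of $\mathbb T_L$ at scale $\ell$. We call $\mathcal C$ *sparse* if it is covered by $2J$ cubes of radius $2\ell$. In that case $m:=|\mathcal C|\le CJ\ell^3$.

### B. How improbable is a resonance?

The central estimate is that, for each fixed $E\in I$,

$$\mathbb P\big(\mathcal C\text{ is sparse and }h\text{ on }\mathbb T_L\text{ has an eigenvalue }|\lambda|\le e^{-3t}\big)\le\exp(-L^{1/25}). \tag{14}$$

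We shall show that a resonance requires many occupations to take prescribed values, while sparseness allows only a few prescriptions to be violated.

#### 1. Hits and misses

Fix an ordered set $\Sigma$ of sites of the torus. For $j\in\Sigma$, let $\Pi_j$ project on the sites of $\Sigma$ that come after $j$. Let $h^{j,o}$ be $h$ with $\omega_j$ replaced by $o\in\{0,1\}$.

The pair $(j,o)$ is *critical* if there is a real vector $w$ with

$$w(j)=1,\quad\|w\|\le e^t,\quad\|\Pi_jw\|+\|\Pi_jBw\|\le\varepsilon,\quad\|(1-\Pi_j)h^{j,o}w\|\le\varepsilon e^{-t}. \tag{15}$$

These conditions involve neither $\omega_j$ nor the later occupations in $\Sigma$. The site $j$ is a *hit* if $(j,\omega_j)$ is critical, and a *miss* if $(j,1-\omega_j)$ is critical.

Condition on the occupations outside $\Sigma$, and reveal the others in order. Assign a factor $1+\bar p/2$ to each hit and a factor $1/2$ to each miss.

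If exactly one value is critical at a site, the conditional mean of its factor is at most $(1-\bar p)(1+\bar p/2)+\bar p/2\le1$. If both values are critical, or neither is, the factor is at most one. The product thus has mean at most one, and

$$\mathbb P(\text{at least }n'\text{ hits and at most }M\text{ misses})\le2^M(1+\bar p/2)^{-n'}. \tag{16}$$

#### 2. There are few misses

We claim that, for every $\Sigma$ and $\omega$, the number of misses is at most $[(2\ell+1)^3+1]m$. For sparse $\mathcal C$ this is at most $M=CL^{0.016}$.

Suppose otherwise. Then there are $m+1$ misses $j_0,\dots,j_m$, listed in order, which are good sites at mutual distances greater than $\ell$. Let $w^\alpha$ be their vectors in Eq. (15). We write $O^*$ for a bound up to a fixed power of $L$. Then

$$hw^\alpha=v_\alpha\delta_{j_\alpha}+e_1^\alpha+e_2^\alpha,\qquad v_\alpha=\pm v .$$

Here $\|e_1^\alpha\|\le\varepsilon e^{-t}$, while $e_2^\alpha$ is supported on the sites of $\Sigma$ after $j_\alpha$ and has norm $O^*(\varepsilon)$.

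For $\alpha\le\beta$, the vector $w^\alpha$ has norm at most $\varepsilon$ on the support of $e_2^\beta$. For $\alpha<\beta$ we also have $|w^\alpha(j_\beta)|\le\varepsilon$. Hence

$$\langle w^\alpha,hw^\beta\rangle=v_\alpha\delta_{\alpha\beta}+O^*(\varepsilon). \tag{17}$$

By symmetry of $h$, this holds for all $\alpha,\beta$.

There are $m+1$ vectors and only $m$ bad sites. So some combination $w=\sum c_\alpha w^\alpha$, with $\max|c_\alpha|=1$, vanishes on $\mathcal C$. It satisfies

$$hw=\sum_\alpha c_\alpha v_\alpha\delta_{j_\alpha}+O^*(\varepsilon).$$

Applying Eq. (11) at all good sites gives $\|w\|_\infty\le2K\|hw\|_\infty=O^*(K)$.

Choose $\alpha$ with $|c_\alpha|=1$. Put $j=j_\alpha$, and let $g$ be its vector in Eq. (10). We compute $w(j)$ in two ways. The equality $\langle hw^\alpha,w\rangle=\langle w^\alpha,hw\rangle$ and Eq. (17) give

$$w(j)=c_\alpha+O^*(\varepsilon K).$$

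Equation (11), together with the separation of the misses, gives

$$w(j)=c_\alpha v_\alpha g(j)+O^*(\varepsilon K).$$

Therefore

$$1-v_\alpha g(j)=O^*(\varepsilon K). \tag{18}$$

Since $j$ is good, it also has a vector $g'$ for the opposite occupation, that is, for $h-v_\alpha|j\rangle\langle j|$. Evaluating $\langle g',hg\rangle$ in two ways gives

$$g'(j)[1-v_\alpha g(j)]=g(j)+O(\varepsilon K).$$

It follows that $g(j)=O^*(\varepsilon K^2)$. This contradicts Eq. (18), because $|v|\le\ell$ and $\varepsilon K^2=e^{-8\sqrt\ell}$ is smaller than any power of $1/L$.

#### 3. A resonance produces many hits

Fix $\omega$ in the event of Eq. (14), and let $u$ be a real normalized eigenvector with $|\lambda|\le e^{-3t}$.

By Eq. (11) and $|\lambda|K+\varepsilon<1$, the set $\mathcal C$ is nonempty, and $|u(y)|e^{\mu\,{\rm dist}(y,\mathcal C)}$ attains its maximum on $\mathcal C$. Thus

$$|u(y)|\le e^{-\mu\,{\rm dist}(y,\mathcal C)} .$$

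Number the planes perpendicular to the first axis from $1$ to $N$, and let $\nu_r$ be the norm of $u$ on plane $r$. By sparseness, at least $N/3J$ consecutive planes contain no bad site. Since $\mu\ge1/\ell$, we may shift the numbering cyclically so that

$$\nu_r\le e^{-t}\quad\text{for }N-t<r\le N. \tag{19}$$

Put $F(r)=\max_{r\le r'\le N}\nu_{r'}$. Appendix B proves that there are planes $r_1<\dots<r_n$ such that

$$n\ge\frac{t^{1/5}}{10\ell},\qquad F(r_{i+1})\le e^{-\ell}F(r_i),\qquad F(r_n)\ge e^{-t/2}. \tag{20}$$

We now choose $\Sigma$ at random, independently of $\omega$:

1. Choose the cyclic shift uniformly.
2. Choose an integer $\varsigma$ uniformly in $[2,\,3\log_2N+3]$.
3. Retain each site independently with probability $2^{-\varsigma}$.
4. Order the retained sites by plane, breaking ties in a fixed way.

With probability $1/N$ the shift is the one used in Eq. (19). Assume that this is so.

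Fix $i$. Let $U_i\ge F(r_i)/N$ be the maximum of $|u|$ on the planes $r_i\le r\le N$. Let $\mathcal N(s)$ count the sites of these planes with $|u|\ge U_i\varepsilon^{2s}$. Since $1\le\mathcal N\le N^3$, some integer $0\le s\le3\log_2N$ satisfies $\mathcal N(s+1)\le2\mathcal N(s)$.

With probability at least $c/\ln N$ we have $1/8<2^{-\varsigma}\mathcal N(s)\le1/4$. Given this, with probability at least

$$\mathcal N(s)2^{-\varsigma}(1-2^{-\varsigma})^{2\mathcal N(s)}\ge1/16,$$

the set $\Sigma$ contains exactly one site $j$ counted by $\mathcal N(s+1)$, and that site is counted by $\mathcal N(s)$.

All later sites of $\Sigma$ then have $|u|\le\varepsilon^2|u(j)|$. Moreover,

$$F(r_i)\ge|u(j)|\ge F(r_i)N^{-1}\varepsilon^{6\log_2N}>e^{-\ell}F(r_i).$$

Different indices $i$ therefore give different sites, and $|u(j)|\ge e^{-t}$. Since $Bu=(\lambda-v\omega)u$, the vector $w=u/u(j)$ satisfies Eq. (15) with $o=\omega_j$. So $j$ is a hit.

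The number of hits found in this way is at most $n$, and its mean is at least $cn/\ln N$. Consequently, with probability at least $c/(N\ln N)$ over $\Sigma$, there are at least $n'=cL^{0.049}/\ln L$ hits.

This holds for every $\omega$ in the event of Eq. (14). By Fubini's theorem and Eq. (16), the probability of that event is at most

$$CN\ln N\;2^M(1+\bar p/2)^{-n'}.$$

Since $\bar pn'\ge cL^{0.043}/\ln L$ and $M=CL^{0.016}$, Eq. (14) follows.

### C. From one scale to the next

Changing one occupation changes the probability of a configuration by a factor of at most $(1-\bar p)/\bar p$. Two sites at distance greater than $2\ell$ are therefore bad at a common energy with probability at most $P_k/\bar p^2$.

If $\mathcal C$ is not sparse, it contains $2J$ sites at mutual distances greater than $2\ell$. Group them into $J$ independent pairs. The probability that $\mathcal C$ fails to be sparse at some $E\in I$ is then at most

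$$(N^6P_k/\bar p^2)^J\le(3^6\ell^{-8})^J\le e^{-2J}.$$

If $\mathcal C$ is sparse and $\|h^{-1}\|\le e^{4t}$ on $\mathbb T_L(x)$, Appendix C gives Eq. (12). The site $x$ is then regular at scale $L$, with rate $\mu_{k+1}$.

Take two disjoint cubes of radius $L$ whose bad sets are sparse at every energy. If both centers are irregular at $E$, both tori have an eigenvalue of modulus less than $e^{-4t}$.

By Eq. (6), each ordered eigenvalue decreases with $E$ at a rate between $c$ and $C$. So $E$ lies within $Ce^{-4t}$ of one of at most $N^3$ energies in $I$ determined by the first cube. At that energy the second torus has an eigenvalue of modulus at most $e^{-3t}$.

The two cubes are independent. Conditioning on the first and applying Eq. (14) to the second gives

$$P_{k+1}\le2e^{-2J}+N^3\exp(-L^{1/25})\le\exp(-L^{1/100}).$$

This proves Eq. (13).

### D. Return to the matter wave

*Absence of spreading.* Let $|x-y|>4L_k$, and let $K,\varepsilon$ now refer to scale $L_k$. Except with probability $(2L_k+1)^6P_k$, at each $E\in I$ all sites of $\Lambda_{L_k}(x)$ are regular, or all sites of $\Lambda_{L_k}(y)$ are.

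Partition $I$ into $O(1/\varepsilon)$ intervals $I_s$ of length at most $\varepsilon$, and choose $E_s\in I_s$. Suppose that the first alternative holds at $E_s$. Let $\psi$ be a unit vector in the range of the spectral projector $P(I_s)$.

Then $\|(H-E_s)\psi\|\le\varepsilon$, and $\|u\|\le C$ by Eq. (2). Equations (8) and (11) give $|u_j|\le CK\varepsilon$ on $\Lambda_{L_k}(x)$, and hence $\|\chi_x\psi\|\le CK\varepsilon$.

Let $I_x$ be the union of these intervals. Then

$$\|\chi_xP(I_x)\|^2\le\sum_{I_s\subset I_x}\|\chi_xP(I_s)\|^2\le CK^2\varepsilon=CK^{-8}.$$

The remaining intervals obey the same bound with $y$ in place of $x$. So $\|\chi_xF(H)\chi_y\|\le CK^{-4}$ for every $F$ allowed in (b). Choosing the largest $k$ with $4L_k<|x-y|$ proves (b) for any $\gamma<10^{-5}$.

*Pure point spectrum.* By (b), almost surely $\sup_\tau\|\mathbf 1_{|\mathbf r|>R}\,e^{-iH\tau}P(I)\chi_y\|\to0$ as $R\to\infty$, for every $y$. The RAGE theorem and the compactness noted in Sec. II A imply that the spectrum in $I$ is pure point.

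*Exponential decay.* An eigenfunction with energy $E\in I$ has $h(E)u=0$ with $0\ne u\in\ell^2$. Choose $x$ with $u(x)\neq0$. By Eq. (11), $x$ is irregular at all large scales.

By the Borel–Cantelli lemma, almost surely for every $x$ and all large $k$, no site of the shell $2L_k<|y-x|\le8L_{k+1}$ is irregular at scale $L_k$ at the same energy as $x$. The whole shell is therefore regular at $E$.

Let $D(y)$ be the distance from $y$ to the complement of the shell. Equation (11) shows that $|u(y)|e^{\mu_kD(y)}\le\|u\|_\infty$. Thus

$$|u(y)|\le\|u\|_\infty e^{-\mu_k|y-x|/2}\qquad\text{for }4L_k\le|y-x|\le4L_{k+1}.$$

Equation (8) transfers this decay to $\psi$. The criterion is proved, and with it Results 1 and 2.

### E. Lifetimes in an open sample

We prove Result 3. The interval $I$ almost surely contains eigenvalues. So, for some $C_0$, there is with positive probability a normalized eigenfunction with energy in $I$ and $\|\chi_j\psi\|\le C_0e^{-|j|/\xi}$ for all $j$.

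Apply the ergodic theorem on a sublattice $s\mathbb Z^3$. For large $L$ it gives at least $cL^3$ eigenfunctions obeying the translated bound, centered at distinct points of $s\mathbb Z^3\cap\Lambda_{L/2}(0)$. If $s$ is large, their Gram matrix is at least $1/2$.

For any unit vector $\psi$ in their span, both $e^{-iH\tau}\psi$ and $He^{-iH\tau}\psi$ then have norm at most $e^{-cL}$ on $|\mathbf r|>3L/4$, uniformly in $\tau$.

Take a smooth cutoff $\chi$ with uniformly bounded derivatives, equal to one for $|\mathbf r|\le L-2$ and to zero for $|\mathbf r|\ge L$, and constant in a fixed neighborhood of each site. It maps the domain of $H$ into that of $H_L$, and

$$H_L\chi-\chi H=-2\nabla\chi\cdot\nabla-\Delta\chi .$$

The coefficients on the right are supported near the boundary and away from the sites. Interior elliptic estimates and Duhamel's formula give

$$\|e^{-iH_L\tau}\chi\psi-\chi e^{-iH\tau}\psi\|\le C|\tau|e^{-cL}.$$

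Since $\|\chi\psi\|\ge1-e^{-cL}$, the vectors $\chi\psi$ form the required subspace, after decreasing $c$.

## V. Experimental outlook and conclusions

We have proved that identical scatterers on randomly chosen lattice sites localize a matter wave at positive energy in three dimensions. No continuous source of disorder is needed. The extensive number of trapped states and their exponentially long lifetimes, inferred numerically in [2], now hold as lower bounds.

The nearly full lattice emerges as a promising regime. For $a=d/2$, localization covers as much of the range below the recoil energy as one wishes. On any fixed compact set of allowed energies, the localization length stays bounded as $p\to1$. The confinement-induced resonance $a=\infty$ also gives positive-energy localization, and so do scattering lengths $a<-4.6\,d$. This does not conflict with the low-filling results of [3], since the mechanism is the band gap of the full lattice.

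The proof has limitations:

- Its constants are far too large to specify an experiment.
- The intervals omitted in Result 1 contain any levels of isolated vacancies and small vacancy clusters, so the density of the states that it covers is positive but very small.
- The particular choice $p=0.1$, $a=d$ simulated in [2] is not covered, and we do not locate a mobility edge.

The point-scatterer description itself requires the effective range to be small compared with the wavelength [2].

## Appendix A: Dependence of the lattice sum on one momentum component

For $E=-\kappa^2<0$, Poisson summation turns Eq. (3) into

$$S_E=-\kappa+\sum_{j\ne0}\frac{e^{-i\theta\cdot j-\kappa|j|_2}}{|j|_2}.$$

Write $\theta=(\theta_1,\theta_\perp)$ and, for $n\in\mathbb Z^2$, put $\kappa_n^2=(\theta_\perp+2\pi n)^2-E$. Poisson summation in the plane $j_1=r\ne0$ gives the contribution $e^{-i\theta_1r}\sum_n(2\pi/\kappa_n)e^{-\kappa_n|r|}$.

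Sum over $r$ and subtract the value at $\theta_1=\pi$. With $X=\cos\theta_1$, this gives

$$S(X)=S(-1)+\sum_nw_n\frac{X+1}{X_n-X},\qquad X_n=\cosh\kappa_n,\qquad w_n=\frac{2\pi\tanh(\kappa_n/2)}{\kappa_n}. \tag{A1}$$

Both sides are meromorphic in $E$, so the identity extends to $E<\pi^2$.

There $\kappa_n^2>-\pi^2$, and hence $X_n>-1$ and $w_n>0$. So $S$ increases with $X$ between its poles. Uniformly on $I_0$, the value $S(-1)$ is bounded and $c/(1+|\kappa_n|)\le w_n\le C$.

## Appendix B: An eigenvector takes many different magnitudes

We prove Eq. (20). Continue $u$ periodically and put $q=Bu=(\lambda-v\omega)u$, so that $|q|\le2\ell|u|$ at every site. Let $u_r,q_r$ be the restrictions to plane $r$, and put $A=t^{1/5}=\ell^{50}$.

**First case: no large drop.** Suppose that $F(r+1)\ge e^{-A^4}F(r)$ whenever $F(r)\ge e^{-t/2}$. Start at $r_1=1$, where $F(1)\ge N^{-1/2}$. Let $r_{i+1}$ be the first plane with $F\le e^{-\ell}F(r_i)$.

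Each step lowers $\ln F$ by at most $\ell+A^4$. We thus obtain at least $A/3$ planes with $F\ge e^{-t/2}$, which is enough.

**Second case: a large drop.** Otherwise there is a plane, which we relabel $0$, with $\nu_0=F(0)\ge e^{-t/2}$ and $F(1)<\eta:=e^{-A^4}\nu_0$.

By Eq. (19), this plane is at least $t$ planes from the end of the period. Since $\eta\ge e^{-t}$ and all $\nu_r\le1$, we have

$$\nu_r\le\eta e^r\qquad(r\ge1). \tag{B1}$$

For $\kappa\ge\ell$, let $l(\kappa)\ge0$ maximize $\nu_{-l}e^{-\kappa l}$, and call the maximum $\mathfrak m(\kappa)\ge\nu_0$. The integer $l(\kappa)$ is nonincreasing in $\kappa$. It is less than $t/2$, and $\nu_{-l}\ge\nu_0$, so Eq. (19) keeps the plane $-l$ inside the chosen period.

Maximality gives $F(-l)=\nu_{-l}$ and, if $l\ge1$, $F(1-l)\le e^{-\ell}F(-l)$. It therefore suffices to show that the integers $l(3\ell i)$, for $1\le i\le A/7\ell$, are all distinct.

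Suppose that $l$ is a maximizer at both $3\ell i$ and $3\ell(i+1)$. Put $\kappa=3\ell i+\ell$. Let $\kappa'$ be either $\kappa$ or $\kappa+1$, so that $\kappa'\le A/2$, and put $z=-e^{-\kappa'}$. Then

$$\nu_{-l'}e^{-\kappa'l'}\le\mathfrak m(\kappa')e^{-\ell|l'-l|}\qquad(l'\ge0).$$

The generating functions $\tilde u(z)=\sum_{l'\ge0}u_{-l'}z^{l'}$ and $\tilde q(z)=\sum_{l'\ge0}q_{-l'}z^{l'}$ are thus dominated by one term:

$$\|z^{-l}\tilde u-u_{-l}\|+\|z^{-l}\tilde q-q_{-l}\|\le C\ell e^{-\ell}\nu_{-l}. \tag{B2}$$

We next relate $\tilde u$ to $\tilde q$. At each transverse momentum of the torus, define

$$D(X)=\prod_{n:\ {\rm Re}\,\kappa_n\le A+1}(X_n-X),\qquad Y(X)=D(X)\,[S(X)+\zeta].$$

The product has $O(A^2)$ factors, and it removes all poles of Eq. (A1) in the strip $|{\rm Im}\,\theta_1|\le A$. In that strip, $D$ and $Y$ are bounded by $e^{CA^3}$. Their Fourier coefficients therefore satisfy

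$$|D_r|,\ |Y_r|\le e^{CA^3-A|r|},$$

uniformly in $\theta_\perp$. Since $Y\hat B=D$, we have $D*u=Y*q$, the convolution being taken over the plane index.

Let $u^-,q^-$ be the parts on $r\le0$, and $u^+,q^+$ the parts on $r\ge1$. Define

$$G=D*u^--Y*q^-=Y*q^+-D*u^+ .$$

The second expression and Eq. (B1) give $\|G_r\|\le e^{CA^3}\eta e^r$ for all $r$. The first gives $\|G_r\|\le e^{CA^3-Ar}\mathfrak m(\kappa')$ for $r\ge0$.

Use the former bound for $r\le A^{5/2}$ and the latter beyond. With $X'=(z+z^{-1})/2=-\cosh\kappa'$,

$$\|D(X')\tilde u-Y(X')\tilde q\|=\Big\|\sum_rG_rz^{-r}\Big\|\le e^{CA^3}\big(e^{A^{7/2}-A^4}+e^{-A^{7/2}/2}\big)\mathfrak m(\kappa')\le e^{-\ell}\mathfrak m(\kappa').$$

Every factor of $D(X')$ exceeds one, and Eq. (A1) gives $|S(X')+\zeta|\le CA^2$. Dividing by $D(X')z^l$ and using Eq. (B2), we obtain

$$\|u_{-l}-[S(X')+\zeta]q_{-l}\|\le C\ell A^2e^{-\ell}\nu_{-l}. \tag{B3}$$

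This holds at both $X'=-\cosh\kappa$ and $X''=-\cosh(\kappa+1)$. By Eq. (A1),

$$S(X')-S(X'')=\sum_n\frac{w_n(X_n+1)(X'-X'')}{(X_n-X')(X_n-X'')}\ge\frac cA .$$

Indeed all terms are positive, and for every $\theta_\perp$ some $\kappa_n$ lies in $[\kappa,\kappa+7]$.

Subtracting the two relations (B3) gives $\|q_{-l}\|\le C\ell A^3e^{-\ell}\nu_{-l}$. Substituting back gives $\nu_{-l}\le C\ell A^5e^{-\ell}\nu_{-l}$, which is impossible for large $\ell$. This proves Eq. (20).

## Appendix C: Spatial decay of the Green's function

**Crossing the bad sites.** Suppose that $\mathcal C$ is sparse and $\|h^{-1}\|\le e^{4t}$ on $\mathbb T_L(x)$. Put $u=h^{-1}\delta_x$ and $W=5t/\mu$.

For real $s$, let $\varrho(s)$ be the distance from $s$ to the set $\{0\}\cup\{|y-x|:y\in\mathcal C\}$. Let $\mathcal S=\{s:\varrho(s)<W\}$, and let $\phi(s)$ be the length of $[0,s]\setminus\mathcal S$. The weight

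$$\Phi(s)=\mu\phi(s)+\mu\min(W,\varrho(s))$$

is $\mu$-Lipschitz and vanishes at $0$. It also satisfies

$$\Phi(s)\ge\mu s-(2J+1)(4\ell+10t)\ge\mu s-\sqrt L/4 .$$

Let $U=\max_ye^{\Phi(|y-x|)}|u(y)|$, attained at $y_*$. If $y_*$ is good, Eq. (11) gives $U\le K+\varepsilon U$.

If $y_*$ is bad, consider the component of $\mathcal S$ that contains $|y_*-x|$. On it $\phi$ is a constant $\phi_*$, and $\Phi(|y_*-x|)=\mu\phi_*$. At its positive endpoints, $\Phi=\mu\phi_*+5t$.

Let $\chi$ be the indicator of the corresponding shell of sites. If $\chi(y)\ne\chi(y')$, an endpoint lies between their radii, so

$$|u(y')|\le Ue^{-\mu\phi_*-5t+\mu|y-y'|}.$$

By Eq. (6), $\|[B,\chi]u\|\le CN^{3/2}Ue^{-\mu\phi_*-5t}$.

Now $h(\chi u)=\chi(x)\delta_x+[B,\chi]u$, and $\chi(x)=1$ implies $\phi_*=0$. Hence

$$U\le e^{4t}+CN^{3/2}e^{-t}U .$$

In both cases $U\le2e^{4t}$, which gives Eq. (12).

**Removing the periodic boundary conditions.** Assume Eq. (12). Let $g$ be the restriction to $\Lambda_L(x)$ of the periodic Green's function $u$. Put $r=hg-\delta_x$ on $\mathbb Z^3$, and $\mu'=\mu-11/\sqrt L$. Then

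$$\sum_y|g(y)|e^{\mu|y-x|}\le N^3e^{\sqrt L/2}\le e^{\sqrt L}.$$

Outside the cube $r=Bg$. By Eq. (6), its sum with weight $e^{\mu'|y-x|}$ is at most $CN^3e^{\sqrt L/2-11\sqrt L}$.

Inside the cube, $r(y)=-\sum_{y'\notin\Lambda_L(x)}B(y-y')u(y')$. The torus distance from such a $y'$ to $x$ is at least $L-|y-y'|$, so $|r(y)|\le Ce^{\sqrt L/2-\mu L}$. The weighted sum obeys the same bound as before.

The total is less than $e^{-10\sqrt L}$. Thus $x$ is regular at scale $L$, with rate $\mu'$.
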